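\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\gr}{\operatorname{grade}}
\newcommand{\Syz}{\operatorname{Syz}}

\begin{document}
\title{Singularities of preimages of hypersurfaces\\ via matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
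\maketitle

\begin{abstract}
For a nonlinear hypersurface in complex projective space we prove a Bertini theorem
with no genericity assumption: pulling back by an arbitrary endomorphism divides the
codimension of the singular locus by at most three. The constant is optimal in every
dimension. The proof rests on an inequality of principal ideal type for Koszul matrix
factorizations of zero.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F:\PP^n\to\PP^n$ be a nonconstant morphism of complex projective spaces, given by
forms $\phi=(\phi_0,\ldots,\phi_n)$, and let $Y=\{f=0\}$ be a hypersurface. Its preimage
$F^{-1}(Y)$ is the hypersurface scheme $\{f\circ\phi=0\}$. When $Y$ is smooth, Kleiman's
form of the Bertini theorem~\cite{Kl} shows that the preimage of a general translate of $Y$
is smooth. In many questions, however, the hypersurface cannot be moved. It may be
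invariant under $F$, or lie in the branch locus. This leads to the following problem:
\emph{how large can the singular locus of $F^{-1}(Y)$ be when nothing is assumed about $F$?}

For a hyperplane there is no restriction, as one sees by squaring the coordinates. So we
assume that $\deg Y\geq2$. If $F$ is replaced by a linear embedding, the answer is a
classical case of Zak's theorem on tangencies.

\begin{thm}[{\sf Tangencies with linear spaces, see~\cite[Chapter I]{Za}}]
Let $Y\subset\PP^n$ be a smooth hypersurface of degree at least two, and let $L\not\subset Y$
be a linear subspace of codimension $k$. Then $\dim\Sing(Y\cap L)\leq k-1$.
\end{thm}

Nonlinear maps behave differently. For instance, the symmetric square of the map
$t\mapsto t^2$, one of the endomorphisms of $\PP^2$ considered by Ueda~\cite{Ue}, is branched
along a smooth conic. The preimage of this conic is not even reduced. The earlier positive
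results concern the components of the preimage. By the work of Paranjape and
Srinivas~\cite{PS}, Cerveau and Lins Neto~\cite{CL}, and Beauville~\cite{Be}, a smooth
nonlinear hypersurface of positive dimension is never totally invariant under a
noninvertible endomorphism. Mabed~\cite{Ma} treated totally invariant hypersurfaces with
isolated singularities. Sheppard~\cite{Sh} proved that a nonconstant morphism $X\to Y$
between smooth hypersurfaces of general type in $\PP^n$, $n\geq4$, comes from an
endomorphism $F$ with $X=F^{-1}(Y)$. We know of no earlier estimate, valid for all $F$, which
makes the codimension of $\Sing F^{-1}(Y)$ grow with $n$, and we have not seen the problem
stated in this generality.

In this paper we find the optimal estimate. For a hypersurface scheme $Y\subset\PP^n$ put
$$c(Y):=\codim_{\PP^n}\Sing Y,$$
with the convention that $c(Y)=n+1$ if $Y$ is smooth.

\begin{thm}[{\sf Bertini theorem for arbitrary endomorphisms}]\label{main}
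Let $Y\subset\PP^n$ be a complex hypersurface of degree at least two and let
$F:\PP^n\to\PP^n$ be a nonconstant morphism. Then
\begin{equation}\label{eq:main}
c\big(F^{-1}(Y)\big)\ \geq\ \frac{c(Y)}{3}.
\end{equation}
For all $1\leq c\leq n+1$ there exist a quadric $Y$ and a morphism $F$ with $c(Y)=c$ and
$c(F^{-1}(Y))=\lceil c/3\rceil$.

In particular, the largest dimension of the singular locus of a preimage of a smooth nonlinear
hypersurface in $\PP^n$ is $\lfloor(2n-1)/3\rfloor$.
\end{thm}

\begin{crl}\label{normal}
Let $Y\subset\PP^n$ be a smooth complex hypersurface of degree at least two. Then its preimage
under every nonconstant endomorphism is reduced if $n\geq3$, normal if $n\geq6$, and locally
factorial if $n\geq12$. The first two bounds cannot be lowered.
\end{crl}

Thus the example of the conic has no analog in higher dimensions: for $n\geq3$, the branch
locus of an endomorphism of $\PP^n$ contains no smooth hypersurfaces other than hyperplanes.

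We obtain~\eqref{eq:main} from an affine statement, in which the source may have any dimension
and $df$ is replaced by an arbitrary $1$-form. Call a polynomial map $\phi:\C^r\to\C^N$
\emph{quasihomogeneous} if there are positive weights of the variables for which each
component $\phi_a$ is homogeneous of some positive degree $q_a$. Such a map is finite if and
only if $\phi^{-1}(0)=\{0\}$. We write $Z(\omega)$ for the zero scheme of a $1$-form and $\dim_0$
for the dimension at the origin.

\begin{thm}[{\sf Zeros of pulled back forms}]\label{forms}
Let $\phi:\C^r\to\C^N$ be a finite quasihomogeneous map, and let $\omega$ be a polynomial
$1$-form on $\C^N$ vanishing at the origin. Then
\begin{equation}\label{eq:forms}
3\dim_0Z(\phi^*\omega)\ \leq\ 2N+\dim_0Z(\omega).
\end{equation}
\end{thm}

Hence~\eqref{eq:main} also holds for the zero loci of the twisted $1$-forms which define
codimension one distributions on $\PP^n$. A version for complete intersections is given in
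Corollary~\ref{ci}.

The heart of the matter is a statement of commutative algebra. For a Noetherian local ring $A$
and a vector $\be\in A^N$ with entries in the maximal ideal, let $(\be)$ be the ideal of its entries,
put $\codim(\be)=\dim A-\dim A/(\be)$, and let $\Syz(\be)=\{u\in A^N \mid \be^Tu=0\}$.

\begin{thm}[{\sf Nonminimal syzygies}]\label{syz}
Let $(A,\fm)$ be a Noetherian local ring containing a field. If $\al,\be\in A^N$ satisfy
$\al\in\fm\cdot\Syz(\be)$ and $(\be)\subset(\al)$, then
$$2\codim(\al)+\codim(\be)\ \leq\ 2N.$$
\end{thm}

The closest earlier result is the generalized principal ideal theorem of Eisenbud and
Evans~\cite{EE} (see also~\cite{EHU}). For a domain $A$ and $\be\neq0$, it deduces from the first
hypothesis that $(\al)$ has height at most $N-1$. We follow~\cite{EE} in using big Cohen-Macaulay
objects to pass from codimension to grade. We then consider the Koszul matrix factorization
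$\{\al,\be\}$ of zero. The first hypothesis produces a cycle in its tensor product with the Koszul
complex of $\fm$, and the second produces such a cycle for the dual factorization. Large grades
allow us to shorten both cycles, but they prevent the pairing of the two from being short.

The same method shows that for smooth hypersurfaces of large degree the constant $1/3$
improves to almost $1/2$.

\begin{thm}[{\sf Dependence on the degree}]\label{degree}
Let $c(n,d)$ be the minimum of $c(F^{-1}(Y))$ over all smooth complex hypersurfaces
$Y\subset\PP^n$ of degree $d\geq3$ and all nonconstant endomorphisms $F$. Then
$$\left\lceil\frac{d-2}{2d-3}\,(n+1)\right\rceil\ \leq\ c(n,d)\ \leq\
\left\lceil\frac{d-1}{2d-1}\,(n+1)\right\rceil .$$
In particular, $c(n,d)=\lceil(n+1)/2\rceil$ whenever $2d\geq n+5$.
\end{thm}

We do not determine $c(n,d)$ for all pairs $(n,d)$, and we do not know whether
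Theorem~\ref{forms} holds for finite germs which are not quasihomogeneous.

\subsection*{Plan of the paper}
Section~\ref{sec-prelim} fixes notation for exterior algebras and states the results on
Koszul complexes and big Cohen-Macaulay algebras that we use.

In Section~\ref{sec-koszul} we construct the two cycles, shorten them, and study their pairing.
This proves Theorem~\ref{syz}.

Section~\ref{sec-sing} contains the proof of Theorem~\ref{forms} and of the lower bounds in
Theorems~\ref{main} and~\ref{degree}. The examples which give the upper bounds are constructed in
Section~\ref{sec-ex}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Exterior algebras and Koszul factorizations}
Let $B$ be a commutative ring, not necessarily Noetherian. Given finite families of odd variables
$e=(e_1,\ldots,e_N)$, $\xi=(\xi_1,\ldots,\xi_r)$, and so on, we denote by $\La(e,\xi,\ldots)$ the
exterior algebra over $B$ on all of them. The partial derivatives with respect to these
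variables are odd derivations, acting from the left, and they anticommute. For
$\al,\be\in B^N$ and $x\in B^r$ we put
$$\al\cdot e=\sum_a\al_ae_a,\qquad \iota_\be=\sum_a\be_a\frac{\partial}{\partial e_a},\qquad
\iota_x=\sum_\nu x_\nu\frac{\partial}{\partial\xi_\nu}.$$
We use the same symbol for an element and for the operator of left multiplication by it.
Then $(\al\cdot e+\iota_\be)^2=\al^T\be$. The module $\La(e)$ with this odd operator is the
\emph{Koszul matrix factorization} $\{\al,\be\}$ of $\al^T\be$ (see~\cite{BGS,PV}).

If $z=\sum_k z_k$ is a sum of monomials of degree two in the odd variables, with coefficients in $B$,
we set $\exp z=\prod_k(1+z_k)$. Let $\de$ be a $B$-linear combination of the partial derivatives.
Since $(\de z_k)z_k=0$, the Leibniz rule gives
\begin{equation}\label{eq:exp}
\de(\exp z)=(\de z)\exp z
\end{equation}
in any characteristic.

\subsection{Grade and big Cohen-Macaulay algebras}

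\begin{df}
Let $\al\in B^N$ be such that $(\al)\neq B$. The \emph{grade} of $\al$ is the least $i$ for which the
complex $(\La(e),\al\cdot e)$ has nonzero cohomology in degree $i$.
\end{df}

Clearly $\gr\al\leq N$. We need two standard properties, which hold over any commutative ring
(see~\cite[Proposition 1.6.10 and Theorem 1.6.16]{BH}).
\begin{itemize}
\item By self-duality, the complex $(\La(e),\iota_\al)$ is exact in degrees $i>N-\gr\al$.
\item If $(\al)$ contains a regular sequence of length $k$, then $\gr\al\geq k$.
\end{itemize}

Let $A$ be a standard graded domain over a field of characteristic $p>0$. Its \emph{graded absolute
integral closure} $A^{+GR}$ is the largest $\Q_{\geq0}$-graded domain which is an integral
graded extension of $A$. It is a union of finite graded extensions of $A$ and contains the
$p$th roots of all its homogeneous elements.

\begin{thm}[{Hochster and Huneke~\cite[Section 8 and Theorem 5.15]{HH}}]\label{HH}\
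\begin{enumerate}[(i)]
\item A Noetherian local ring $(A,\fm)$ containing a field has a commutative algebra $B$ such that
$\fm B\neq B$ and every system of parameters of $A$ is a regular sequence on $B$.
\item If $A$ is a standard graded domain over a field of positive characteristic, then every
homogeneous system of parameters of $A$ is a regular sequence on $A^{+GR}$.
\end{enumerate}
\end{thm}

\section{Koszul factorizations of zero}\label{sec-koszul}

In this section we prove Theorem~\ref{syz}. Until Section~\ref{sec-proof-syz} we fix a commutative
ring $B$, a vector $x\in B^r$ with $(x)\neq B$, an $N\times r$ matrix $U$, an $N\times N$ matrix $H$,
and vectors $\al,\be\in B^N$ such that
\begin{equation}\label{eq:setup}
\al=Ux,\qquad \be=H^T\al,\qquad \be^TU=0.
\end{equation}
It follows that $(\be)\subset(\al)\subset(x)$ and $\al^T\be=0$.

\subsection{Two cycles}
Let $e^*=(e^*_1,\ldots,e^*_N)$ be another family of odd variables and let
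$\iota^*_\al=\sum_a\al_a\,\partial/\partial e^*_a$. Consider the operators
\begin{align*}
\cD&=\al\cdot e+\iota_\be+\iota_x&&\text{on }\La(e,\xi),\\
\cD^*&=-\be\cdot e^*+\iota^*_\al+\iota_x&&\text{on }\La(e^*,\xi).
\end{align*}
Both have square zero and vanish modulo $(x)$. For an element $v$ of either algebra, we denote by
$v^{i,j}$ its component of degree $i$ in $e$ (or $e^*$) and degree $j$ in $\xi$. The \emph{length} of $v$
is the largest $j$ which occurs. We call $v$ \emph{triangular} if $v^{i,j}=0$ for $i<j$. Put
\begin{equation}\label{eq:z}
z=\sum_{a,\nu}U_{a\nu}e_a\xi_\nu,\qquad z^*=\sum_{a,b}H_{ab}\,e^*_a\eta_b,\qquad\text{where }
\eta_b=e^*_b-\sum_\nu U_{b\nu}\xi_\nu .
\end{equation}

\begin{lem}\label{cycles}
The elements $\exp z$ and $\exp z^*$ are even triangular cycles for $\cD$ and $\cD^*$, respectively.
\end{lem}

\begin{proof}
The monomials of $z$ and $z^*$ have bidegree $(1,1)$ or $(2,0)$, so both exponentials are even and
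triangular. By~\eqref{eq:setup},
$$(\iota_\be+\iota_x)z=\sum_\nu(\be^TU)_\nu\xi_\nu-\sum_a(Ux)_ae_a=-\al\cdot e.$$
Next, $(\iota^*_\al+\iota_x)\eta_b=\al_b-(Ux)_b=0$, and therefore
$$(\iota^*_\al+\iota_x)z^*=\sum_{a,b}\al_aH_{ab}\,\eta_b=\sum_b\be_b\eta_b=\be\cdot e^*.$$
Now apply~\eqref{eq:exp}.
\end{proof}

In our applications the coefficients of $\exp z$ are Jacobian minors. Cycles obtained in this way
from the Euler identity also appear in Herzog's description of Koszul homology~\cite{He}.

\subsection{Shortening the cycles}

\begin{lem}\label{short}
There exist an even $\cD$-cycle $v$ of length at most $N-\gr\be$ and an even $\cD^*$-cycle $v^*$ of
length at most $N-\gr\al$ such that
\begin{equation}\label{eq:congr}
v\equiv\exp z,\qquad v^*\equiv\exp z^*\qquad\text{modulo }(x).
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be an even triangular $\cD$-cycle of length $j>N-\gr\be$, and let $i$ be minimal with
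$v^{i,j}\neq0$. The component of $\cD v=0$ in bidegree $(i-1,j)$ reads
$$0=\iota_\be v^{i,j}+(\al\cdot e)v^{i-2,j}+\iota_xv^{i-1,j+1}=\iota_\be v^{i,j}.$$
The part of $\La(e,\xi)$ of degree $j$ in $\xi$ is a direct sum of copies of $(\La(e),\iota_\be)$,
and $i\geq j>N-\gr\be$. Hence $v^{i,j}=\iota_\be w$ for some $w$ of bidegree $(i+1,j)$.

Replace $v$ by $v-\cD w$. This removes the component of bidegree $(i,j)$, and the only other
components which change have bidegrees $(i+2,j)$ and $(i+1,j-1)$. So the new element is again an
even triangular cycle, and it is congruent to the old one modulo $(x)$. Either its length is smaller,
or its length is the same and the index $i$ is larger. Since $i\leq N$, the procedure stops after
finitely many steps. Starting from $\exp z$, we obtain the required cycle $v$.

The cycle $v^*$ is obtained from $\exp z^*$ in the same way, with $(-\be,\al)$ in place of $(\al,\be)$.
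\end{proof}

\subsection{The pairing}
Define a $B$-linear map $\tau:\La(e,e^*)\to B$ as follows. It takes the value $1$ on
$\prod_{a\in I}e^*_ae_a$ for every $I\subset\{1,\ldots,N\}$, including $I=\emptyset$. It vanishes on a monomial
if, for some $a$, this monomial contains exactly one of $e_a$ and $e^*_a$. The next lemma says
that $\tau$ is a pairing between the factorizations $\{\al,\be\}$ and $\{-\be,\al\}$.

\begin{lem}\label{tau}
We have $\tau\circ(\al\cdot e+\iota_\be-\be\cdot e^*+\iota^*_\al)=0$.
\end{lem}

\begin{proof}
The operator in question equals
$$\sum_a\al_a\Big(e_a+\frac{\partial}{\partial e^*_a}\Big)+
\sum_a\be_a\Big(\frac{\partial}{\partial e_a}-e^*_a\Big).$$
Fix $a$, and let $u$ be a monomial which contains neither $e_a$ nor $e^*_a$. The first operator
in parentheses sends $e^*_au$ to $(1-e^*_ae_a)u$ and kills $e_au$. The second sends $e_au$ to
$(1-e^*_ae_a)u$ and kills $e^*_au$. Both send $u$ and $e^*_ae_au$ to multiples of $e_au$ or
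$e^*_au$. All these images lie in the kernel of $\tau$.
\end{proof}

\begin{prop}\label{pairing}
Let $v$ and $v^*$ be even cycles for $\cD$ and $\cD^*$ which satisfy~\eqref{eq:congr}. Then the sum of
their lengths is at least $\gr\al$.
\end{prop}

\begin{proof}
Denote the sum of the lengths by $\ell$.

\medskip\noindent{\sf Step 1.} We construct a cycle of length at most $\ell$ in the tensor product of the
Koszul complexes of $\al$ and $x$.

Introduce odd variables $\theta=(\theta_1,\ldots,\theta_N)$, and let $\hat v\in\La(e,\theta,\xi)$ be
obtained from $v$ by the substitution $e_a\mapsto e_a+\theta_a$. This substitution is an algebra
homomorphism commuting with $\iota_\be$ and $\iota_x$. Therefore
$$(\iota_\be+\iota_x)\hat v=-(\al\cdot e+\al\cdot\theta)\hat v,\qquad
(\iota^*_\al+\iota_x)v^*=(\be\cdot e^*)v^*.$$
Since $\hat v$ is even, the Leibniz rule for $\iota_\be+\iota^*_\al+\iota_x$ gives
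\begin{equation}\label{eq:product}
\big(\al\cdot e+\iota_\be-\be\cdot e^*+\iota^*_\al+\al\cdot\theta+\iota_x\big)(\hat vv^*)=0
\end{equation}
in $\La(e,e^*,\theta,\xi)$. Extend $\tau$ to a map from this algebra to $\La(\theta,\xi)$ by
$\tau(uu')=\tau(u)u'$ for $u\in\La(e,e^*)$ and $u'\in\La(\theta,\xi)$. As $\tau(u)=0$ for odd $u$, the
extension commutes with $\al\cdot\theta$ and $\iota_x$. By~\eqref{eq:product} and Lemma~\ref{tau}, the
element $\gamma=\tau(\hat vv^*)$ satisfies
$$(\al\cdot\theta+\iota_x)\gamma=0.$$
Let $\gamma_j$ be the component of $\gamma$ of degree $j$ both in $\theta$ and in $\xi$. Then
\begin{equation}\label{eq:zigzag}
(\al\cdot\theta)\gamma_j+\iota_x\gamma_{j+1}=0\quad\text{for all }j,\qquad
\gamma_j=0\quad\text{for }j>\ell .
\end{equation}
Setting $\theta=\xi=0$ and using~\eqref{eq:congr} and~\eqref{eq:z}, we find
\begin{equation}\label{eq:unit}
\gamma_0\equiv\tau\Big(\exp\sum_{a,b}H_{ab}e^*_ae^*_b\Big)=1\qquad\text{modulo }(x).
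\end{equation}

\medskip\noindent{\sf Step 2.} We show that such a cycle cannot exist if $\ell<\gr\al$.

Suppose that $\ell<\gr\al$. By descending induction on $j\geq0$ we find elements $w_j$, of degree $j-1$ in
$\theta$ and $j$ in $\xi$, such that
\begin{equation}\label{eq:boundary}
\gamma_j=(\al\cdot\theta)w_j+\iota_xw_{j+1}.
\end{equation}
For $j>\ell$ take $w_j=0$. If $j\leq\ell$ and~\eqref{eq:boundary} holds for $j+1$, then
by~\eqref{eq:zigzag}
$$(\al\cdot\theta)(\gamma_j-\iota_xw_{j+1})
=-\iota_x\big(\gamma_{j+1}-(\al\cdot\theta)w_{j+1}\big)=-\iota_x^2w_{j+2}=0.$$
Multiplication by $\al\cdot\theta$ is exact in degree $j<\gr\al$, so $w_j$ exists. For degree reasons
$w_0=0$. Thus $\gamma_0=\iota_xw_1\in(x)$, which contradicts~\eqref{eq:unit}.
\end{proof}

\subsection{Proof of Theorem~\ref{syz}}\label{sec-proof-syz}
Let $x_1,\ldots,x_r$ generate $\fm$. The first hypothesis gives $\al=\sum_\nu x_\nu u_\nu$ with
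$u_\nu\in\Syz(\be)$. Let $U$ be the matrix with columns $u_\nu$. The second hypothesis gives a matrix $H$
with $\be=H^T\al$. So~\eqref{eq:setup} holds in $A$, and hence in the algebra $B$ of Theorem~\ref{HH}(i).
By Lemma~\ref{short} and Proposition~\ref{pairing}, the grades computed over $B$ satisfy
$$\gr\al\leq(N-\gr\be)+(N-\gr\al).$$
By prime avoidance, a proper ideal $I\subset A$ contains $\dim A-\dim A/I$ elements which are part of a
system of parameters. They form a regular sequence on $B$. Therefore $\gr\al\geq\codim(\al)$ and
$\gr\be\geq\codim(\be)$, and the theorem follows. \qed

\begin{rem}
The hypothesis $(\be)\subset(\al)$ is necessary. Let $A=\C[[x_1,\ldots,x_N]]$ with $N\geq3$, let $\be=x$,
and let $\al$ be a general quadratic syzygy of $x$. Then $\al\in\fm\cdot\Syz(\be)$. It is a general section of
the globally generated bundle $\Omega^1_{\PP^{N-1}}(3)$, so $\codim(\al)\geq N-1$, while $\codim(\be)=N$.
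\end{rem}

\section{Singular loci of preimages}\label{sec-sing}

\subsection{Proof of Theorem~\ref{forms}}
Write $\omega=\sum_a\omega_a(y)\,dy_a$ and put
\begin{equation}\label{eq:ab}
\al_a=q_a\phi_a,\qquad \be_a=\omega_a(\phi).
\end{equation}
Since $\omega_a(0)=0$ and $q_a\neq0$, we have $(\be)\subset(\al)$. The pulled back form is
$$\phi^*\omega=\sum_\nu\Big(\sum_a\be_a\frac{\partial\phi_a}{\partial x_\nu}\Big)dx_\nu .$$
Let $(A,\fm)$ be the local ring of $Z(\phi^*\omega)$ at the origin. Over $A$, the vectors
$\partial\phi/\partial x_\nu$ are syzygies of $\be$. If $\rho_\nu$ is the weight of $x_\nu$, the Euler identity
$$\al=\sum_\nu\rho_\nu x_\nu\frac{\partial\phi}{\partial x_\nu}$$
shows that $\al\in\fm\cdot\Syz(\be)$.

Put $s=\dim A$ and $t=\dim_0Z(\omega)$. As $\phi$ is finite, $\dim A/(\al)=0$ and
$$\dim A/(\be)\leq\dim_0\phi^{-1}(Z(\omega))\leq t.$$
Theorem~\ref{syz} now gives $2s+(s-t)\leq2N$, which is~\eqref{eq:forms}. \qed

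\subsection{Hypersurfaces and complete intersections}
From now on $N=n+1$, and $\phi:\C^N\to\C^N$ is given by the forms of degree $m\geq1$ which define $F$.

\begin{proof}[Proof of the inequality~\eqref{eq:main}]
Take $\omega=df$. It vanishes at the origin because $\deg f\geq2$. The cones $Z(df)$ and
$Z(\phi^*df)=Z(d(f\circ\phi))$ have dimensions $N-c(Y)$ and $N-c(F^{-1}(Y))$. Substituting these numbers
in~\eqref{eq:forms}, we get $3c(F^{-1}(Y))\geq c(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{normal}]
For $n\geq3$, $6$, $12$, the inequality~\eqref{eq:main} shows that the singular locus of $X=F^{-1}(Y)$ has
codimension at least $1$, $2$, $4$ in $X$, respectively. Since $X$ is Cohen-Macaulay, the first two
assertions follow from Serre's criteria. The third follows from Grothendieck's
theorem~\cite[Expos\'e XI, Corollaire 3.14]{SGA}: a local complete intersection ring which is factorial
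in codimension at most three is factorial. The quadrics of Proposition~\ref{examples} below have
nonreduced preimages for $n\leq2$ and nonnormal preimages for $n\leq5$.
\end{proof}

Theorem~\ref{forms} does not require $\omega$ to be homogeneous. This lets us treat several equations of
different degrees.

\begin{crl}\label{ci}
Let $Y\subset\PP^n$ be a smooth complex complete intersection of $k$ hypersurfaces of degrees at least two.
Then for every nonconstant endomorphism $F$ of $\PP^n$,
$$\dim\Sing F^{-1}(Y)\ \leq\ \frac{2n+4k-5}{3}.$$
\end{crl}

\begin{proof}
Let $f_1,\ldots,f_k$ be the equations of $Y$, of degrees $d_1,\ldots,d_k$, and put
$f_\lambda=\sum_j\lambda_jf_j$. Let $s$ be the dimension of the cone over $\Sing F^{-1}(Y)$. This cone is
contained in the projection of the closed set
$$\Gamma=\big\{(x,[\lambda])\in\C^N\times\PP^{k-1}\ \big|\ d(f_\lambda\circ\phi)(x)=0\big\},$$
so $\Gamma$ has an irreducible component $\Gamma'$ of dimension at least $s$. The action
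$u\cdot(x,[\lambda_j])=(ux,[u^{-md_j}\lambda_j])$ of $\C^*$ preserves $\Gamma$, and hence $\Gamma'$.
Letting $u\to0$, we find a point $(0,[\lambda])\in\Gamma'$. At this point the fiber of
$\Gamma'\to\PP^{k-1}$ has dimension at least $s-k+1$. Thus
$$\dim_0Z(\phi^*df_\lambda)\geq s-k+1.$$

We may assume that $\lambda_1\neq0$. Near the origin $f_\lambda$ vanishes on its critical set. So a critical
point of $f_\lambda$ near the origin with $f_2=\ldots=f_k=0$ lies on the cone over $Y$, and the differentials
$df_j$ are dependent there. As $Y$ is smooth, such a point is the origin. Hence
$\dim_0Z(df_\lambda)\leq k-1$, and~\eqref{eq:forms} gives $3(s-k+1)\leq2N+k-1$. This is the required bound
for $s-1$.
\end{proof}

\subsection{Hypersurfaces of higher degree}
Here we prove the lower bound in Theorem~\ref{degree}. When $d$ is large, the coefficients of $\exp z^*$ have
large degrees, and this gives a second way to shorten it.

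\begin{lem}\label{high}
Let $A$ be a standard graded domain of dimension $s\geq1$ over $\Bbbk=\overline{\mathbb F}_p$, and let
$B=A^{+GR}$. Let $\al_1,\ldots,\al_N\in A$ be elements of degree $m$ with $\dim A/(\al)=0$. Then every
cycle in the Koszul complex $(\La(e^*),\iota^*_\al)$ over $B$ whose coefficients are homogeneous of degree
greater than $sm$ is a boundary.
\end{lem}

\begin{proof}
After a $\Bbbk$-linear change of basis, $\al_1,\ldots,\al_s$ is a system of parameters. By
Theorem~\ref{HH}(ii), the projection to the Koszul complex of $\al_{s+1},\ldots,\al_N$ over
$B/(\al_1,\ldots,\al_s)$ is a quasi-isomorphism. So it is enough to show that every homogeneous $b\in B$
with $\deg b>sm$ belongs to $(\al_1,\ldots,\al_s)$.

The element $b$ lies in a graded subring which is generated as a $\Bbbk[\al_1,\ldots,\al_s]$-module in
degrees bounded by some number $C$. Let $Q$ be a power of $p$ with $Q\deg b-C>Qsm$. Then $b^Q$ is a
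combination of the generators whose coefficients have degree greater than $Qs$ as polynomials in
$\al_1,\ldots,\al_s$. Hence $b^Q=\sum_{a\leq s}\al_a^Qb_a$ with homogeneous $b_a\in B$. It remains to take $Q$th
roots.
\end{proof}

\begin{prop}\label{lower}
Let $Y=\{f=0\}\subset\PP^n$ be smooth of degree $d\geq3$, and put $s=N-c(F^{-1}(Y))$. Then
\begin{equation}\label{eq:lower}
2s\ \leq\ N+\Big\lfloor\frac{s}{d-1}\Big\rfloor .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $s\geq1$. The coefficients of $f$ and $\phi$ lie in a finitely generated subring of $\C$.
Over a dense open subset of its spectrum, $m$ is invertible and the cones $\phi^{-1}(0)$, $Z(df)$ and
$Z(\phi^*df)$ have fibers of dimensions $0$, $0$ and $s$. Specializing to a closed point of this subset, we
may work over $\overline{\mathbb F}_p$ with $p\nmid m$.

Let $A$ be the coordinate ring of an $s$-dimensional irreducible component of $Z(\phi^*df)$, with its reduced
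structure, and let $B=A^{+GR}$. Put $\al=m\phi$ and $\be_a=(\partial f/\partial y_a)(\phi)$, as
in~\eqref{eq:ab}. Both $(\al)$ and $(\be)$ contain homogeneous systems of parameters of $A$, so both vectors
have grade at least $s$ over $B$. Put $k=\lfloor s/(d-1)\rfloor$. Since $(k+1)(d-1)>s$, we can choose a number
$\varepsilon$, inverse to a power of $p$, such that
\begin{equation}\label{eq:eps}
(k+1)\big((d-1)m-\varepsilon\big)>sm .
\end{equation}
The relations~\eqref{eq:setup} hold in $B$ if we use the vector $(x_\nu^\varepsilon)$ in place of $x$, the matrix
$U_{a\nu}=x_\nu^{1-\varepsilon}\,\partial\phi_a/\partial x_\nu$, and a suitable matrix $H$ with entries of degree
$(d-2)m$. Lemma~\ref{short} provides a cycle $v$ of length at most $N-s$.

We claim that $v^*$ can be chosen of length at most $k$. Extend the grading of $B$ to $\La(e^*,\xi)$ by
$$\deg e^*_a=-\frac{(d-2)m}{2},\qquad\deg\xi_\nu=\varepsilon-\frac{dm}{2}.$$
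Then $z^*$ is homogeneous of degree zero and $\cD^*$ is homogeneous of degree $dm/2$. If $i\geq j>k$, the
component of bidegree $(i,j)$ of an element of degree zero has coefficients of degree
$$i\,\frac{(d-2)m}{2}+j\Big(\frac{dm}{2}-\varepsilon\Big)\ \geq\ j\big((d-1)m-\varepsilon\big)\ >\ sm$$
by~\eqref{eq:eps}. If this component is killed by $\iota^*_\al$, then by Lemma~\ref{high} it equals
$\iota^*_\al w$ for some $w$, which we can take homogeneous of degree $-dm/2$. So the procedure in the proof of
Lemma~\ref{short}, applied to $\exp z^*$, stays in degree zero and can be continued as long as the length exceeds
$k$. This proves the claim.

Now Proposition~\ref{pairing} gives $s\leq(N-s)+k$.
\end{proof}

The inequality~\eqref{eq:lower} implies $(2d-3)s\leq(d-1)N$, that is,
$$c(F^{-1}(Y))=N-s\geq\frac{d-2}{2d-3}\,N.$$

\section{Examples}\label{sec-ex}

\begin{prop}\label{examples}
For all $d\geq2$ and $N\geq1$ there exist a form $f$ of degree $d$ on $\C^N$ with an isolated critical point and a
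finite map $\phi:\C^N\to\C^N$, given by forms of degree $d$, such that the critical set of $f\circ\phi$ contains a
linear subspace of codimension
$$\left\lceil\frac{d-1}{2d-1}\,N\right\rceil .$$
\end{prop}

\begin{proof}
We use three types of pairs $(f,\phi)$. In each of them the source has coordinates named $x$ and $u$, the map
$\phi$ vanishes only at the origin, and $f\circ\phi$ lies in the square of the ideal generated by the
coordinates $u$.

\medskip\noindent{\sf Type} (i): $2d-1$ variables. Let
$$f=y_1\cdots y_d-y_0^d+\sum_{j=1}^{d-2}w_jG_j(y,w),$$
where the $G_j$ are general forms of degree $d-1$, and let $\phi$ be given by
$$y_i=x_i^d\quad(1\leq i\leq d),\qquad y_0=x_1\cdots x_d+u_0^d,\qquad w_j=u_j^d\quad(1\leq j\leq d-2).$$
By the Bertini theorem, $\{f=0\}$ is smooth outside $\{w=0\}$. A critical point with $w=0$ is a critical point
of $y_1\cdots y_d-y_0^d$ at which all $G_j(y,0)$ vanish. The critical set of this binomial is a cone of dimension
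$d-2$, so $d-2$ general forms cut out only the origin. Thus $f$ has an isolated critical point. There are $d-1$
coordinates $u$.

\medskip\noindent{\sf Type} (ii): two variables. Let $f=w^d+wy^{d-1}$, with $y=x^d$ and $w=u^d$.

\medskip\noindent{\sf Type} (iii): one variable. Let $f=w^d$, with $w=u^d$.

\medskip
Write $N=k(2d-1)+j$ with $0\leq j<2d-1$. Take the sum, in disjoint sets of variables, of $k$ forms of type (i),
$\lfloor j/2\rfloor$ forms of type (ii), and one form of type (iii) if $j$ is odd. Let $\phi$ be the product of the
corresponding maps. The sum has an isolated critical point, and its pullback is critical along $\{u=0\}$. This
subspace has codimension
$$k(d-1)+\Big\lceil\frac j2\Big\rceil=k(d-1)+\Big\lceil\frac j2-\frac{j}{2(2d-1)}\Big\rceil
=\left\lceil\frac{d-1}{2d-1}\,N\right\rceil,$$
as required.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Apply Proposition~\ref{examples} with $d=2$ to the first $c$ homogeneous coordinates of $\PP^n$, and extend
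$\phi$ by squaring the remaining ones. We get a quadric $Y$ with $c(Y)=c$ and
$c(F^{-1}(Y))\leq\lceil c/3\rceil$. Equality holds by~\eqref{eq:main}. For $c=n+1$ the singular locus has dimension
$n-\lceil(n+1)/3\rceil=\lfloor(2n-1)/3\rfloor$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{degree}]
The two bounds follow from Propositions~\ref{lower} and~\ref{examples}. If $2d\geq n+5$, then $N<2d-3$, and both
$\frac{d-2}{2d-3}N$ and $\frac{d-1}{2d-1}N$ lie strictly between $(N-1)/2$ and $N/2$. So both bounds are equal to
$\lceil N/2\rceil$.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{forms} is valid over any field whose characteristic does not divide the degrees $q_a$,
normalized so that all weights are integers. Some such restriction is needed, since the Frobenius map pulls every
$1$-form back to zero.
\end{rem}

\end{document}
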